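\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Bx}{\operatorname{Box}}

\begin{document}

\title[Pinched Hadamard manifolds in hyperbolic space]{The optimal dimension for embedding pinched Hadamard manifolds in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many dimensions are needed to realize manifolds of pinched negative curvature inside real hyperbolic space. Every Hadamard manifold of dimension $n+1\geq 3$ with sectional curvature in $[-b^2,-1]$ admits a bi-Lipschitz embedding in the hyperbolic space of dimension $\lfloor (n-1)b\rfloor+3$. For $b>1$ this number cannot be lowered, even for quasi-isometric embeddings. The proof alternates the corrugations of Nash and Kuiper with a folding construction that makes efficient use of the volume of a tubular neighborhood.
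\end{abstract}

\maketitle

\section{Introduction}

The sphere at infinity of a Hadamard manifold of pinched negative curvature is a doubling metric space. By Assouad's theorem \cite{Assouad}, a snowflaked copy of it sits inside some Euclidean space, and hence inside the boundary of a real hyperbolic space $\Hyp^N$. This is the basis of the following well-known result. We call a complete, simply connected Riemannian manifold \emph{$b$-pinched}, $b\geq1$, if its sectional curvatures lie in $[-b^2,-1]$.

\begin{theorem}[Bonk--Schramm]\label{BS}
Every $b$-pinched manifold admits a quasi-isometric embedding in $\Hyp^N$ for some $N$.
\end{theorem}

In fact, \cite{BS} treats all Gromov hyperbolic geodesic spaces with bounded growth at some scale. The theorem leaves open how small $N$ can be. The value given by the proof is inherited from Assouad's theorem. The refinements of Naor--Neiman \cite{NN} and David--Snipes \cite{DS} bound the latter by a large constant multiple of the logarithm of the doubling constant; see Naor--Ren \cite{NR} for recent work on the sharp form of Assouad's theorem, where the dimension is again considered up to constant factors. Snowflake embeddings of low codimension are known in special situations. For instance, David and Toro \cite{DT} embed $(\R^n,|\cdot|^\alpha)$ in $\R^{n+1}$ when $\alpha$ is close to $1$.

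We find the exact answer in terms of the dimension and the pinching. We also obtain a bi-Lipschitz embedding of the manifold itself.

\begin{theorem}\label{main}
Let $X$ be a $b$-pinched manifold of dimension $n+1\geq3$. If $m$ is an integer such that
$$m>1+(n-1)b,$$
then $X$ admits a bi-Lipschitz embedding in $\Hyp^{m+1}$.
\end{theorem}

No homogeneity or group action is assumed. In the quarter-pinched case $b=2$, Theorem \ref{main} yields an embedding in $\Hyp^{2n+1}$. If $b<2$, it yields one in $\Hyp^{2n}$, and the codimension decreases to one as $b$ approaches $1$. All of these targets have dimension less than $2n+3$, the least dimension in which general position makes a map of $X$ injective.

The condition on $m$ cannot be relaxed.

\begin{theorem}\label{sharp}
Let $n\geq2$ and $b>1$. There is a $b$-pinched manifold of dimension $n+1$ that admits no quasi-isometric embedding in $\Hyp^{m+1}$ for any $m\leq1+(n-1)b$.
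\end{theorem}

Thus, for $b>1$, the least $N$ such that $\Hyp^N$ receives every $b$-pinched manifold of dimension $n+1$ is
$$N=\lfloor(n-1)b\rfloor+3,$$
for bi-Lipschitz and for quasi-isometric embeddings alike. Apart from the case of equality, Theorem \ref{sharp} follows from Pansu's computation of the conformal dimension of homogeneous manifolds \cite{Pansu}. The new content of this paper is Theorem \ref{main}.

We deduce Theorem \ref{main} from a statement that is more precise for an individual manifold. In polar coordinates about a point $o\in X$, the metric has the form $dt^2+G_t$, where $G_t$ is a metric on $\Sph^n$. Given $p\in\Sph^n$ and $1\leq t\leq t'$, let $\lambda_1\leq\dots\leq\lambda_n$ be the singular values of the identity map $(T_p\Sph^n,G_t)\to(T_p\Sph^n,G_{t'})$. We consider the condition that, for some constant $C$,
\begin{equation}\label{distortion}
\lambda_1\cdots\lambda_n\leq C\lambda_1^q\qquad\text{for all } p\in\Sph^n \text{ and } 1\leq t\leq t'.
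\end{equation}
The exponent $q$ compares the growth of volume to the slowest growth of length. For homogeneous manifolds, this ratio is the one that appears in Pansu's formula.

\begin{theorem}\label{refined}
Let $X$ be a $b$-pinched manifold of dimension $n+1\geq3$ such that each covariant derivative of the curvature tensor is bounded. If \eqref{distortion} holds for some $q<m$, then $X$ admits a bi-Lipschitz embedding in $\Hyp^{m+1}$.
\end{theorem}

Assouad's construction separates points by giving different scales and locations their own coordinates, and there is no room for this in low codimension. Instead, we realize the spheres of $X$ one after another as submanifolds of $\R^m$, each inside a tubular neighborhood of its predecessor. Displacing a surface in normal directions at successive scales goes back to the von Koch curve and is also the approach of \cite{DT}. The difficulty here is that the spheres grow at different rates in different directions, these directions need not be integrable, and nearly all of the available volume must be used.

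\medskip

\paragraph{\bf Overview.}
Section \ref{notation} fixes terminology and collects estimates for the spheres of a pinched manifold. Theorems \ref{main} and \ref{refined} are proved in Section \ref{proof section}, where we first develop corrugation and folding separately and then combine them. The example for Theorem \ref{sharp} is given in Section \ref{example section}, and Section \ref{questions} lists some remaining problems.

\section{Notation and properties of pinched manifolds}\label{notation}

In Sections \ref{notation} and \ref{proof section} we fix integers $m>n\geq2$ and write
$$c=m-n,\qquad M=\Sph^n,\qquad I=(-1,1).$$
A constant is \emph{absolute} if it depends only on $n$ and $m$. The symbols $\lesssim$ and $\simeq$ denote comparison up to multiplicative constants, whose dependence will be specified. The Euclidean metric is denoted by $e$, and $\theta^2=\theta\otimes\theta$ for a $1$-form $\theta$.

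\subsection{Bounded families}
Consider a family of smooth Riemannian metrics $g$ on $M$, each accompanied by finitely many tensor fields. The family is \emph{bounded} if the injectivity radii have a positive lower bound and, for each $j\geq0$, the $j$th covariant derivatives of the curvature and of the tensor fields are uniformly bounded. We will use two standard facts. First, if one of the tensor fields is a metric $g'\gtrsim g$, then the family is also bounded with respect to $g'$. Second, as $L\to\infty$, the metrics $L^2g$ converge smoothly to $e$ in normal coordinates on balls of any fixed radius, uniformly over the family.

A metric is \emph{tame} if its injectivity radius exceeds $10$ and it is within $1/10$ of $e$ in the $C^4$ norm in every normal coordinate ball of radius $10$. Thus, in a bounded family, all the metrics $L^2g$ are tame once $L$ is large. On a tame manifold, a partition of unity approximates a Lipschitz function within any $\eta>0$ by a smooth function whose first two derivatives are bounded in terms of $n$, $\eta$ and the Lipschitz constant. We refer to this as \emph{smoothing}.

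\begin{lemma}\label{forms}
There is an absolute integer $J$ with the following property. If $g$ is tame, then there are smooth functions $a_j\colon M\to[0,1]$ and $\varphi_j$, $1\leq j\leq J$, with $\varphi_j$ defined on the $1$-neighborhood of the support of $a_j$, such that $\frac12\leq|d\varphi_j|\leq2$, the $C^2$ norms of $a_j$ and $d\varphi_j$ have absolute bounds, and
$$\sum_{j=1}^J a_j^2\,d\varphi_j^2\simeq g$$
with absolute constants. If $g$ ranges over a bounded family, then the family remains bounded when the forms $a_j\,d\varphi_j$ are added to it.
\end{lemma}

\begin{proof}
Color a maximal $1$-separated set with an absolute number of colors so that balls $B(z,3)$ of the same color are disjoint. Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For each color and each $1\leq i\leq n$, let $a=\sum\chi(d(z,\cdot))$, summed over the points of that color, and let $\varphi$ be the $i$th normal coordinate on each of the balls $B(z,3)$.
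\end{proof}

\subsection{Tubes and regular maps}
A \emph{$C$-embedding} is a smooth injection $\Phi$ between Riemannian manifolds of equal dimension such that $|D\Phi|$, $|(D\Phi)^{-1}|$ and $|\nabla D\Phi|$ are at most $C$. By the chain rule, this class is closed under composition, with control of the constant. A \emph{$C$-tube} for $g$ is a $C$-embedding
$$\Psi\colon(M\times I^c,\,g+dw^2)\to\R^m,$$
and its \emph{core} is $\Psi(\cdot,0)$. A smooth map $f\colon M\to\R^m$ is \emph{$C$-regular} for $g$ if
\begin{equation}\label{separation}
C^{-1}\min\{1,d_g(p,p')\}\leq|f(p)-f(p')|\leq C\,d_g(p,p')\qquad\text{for all }p,p'\in M,
\end{equation}
if $|\nabla df|\leq C$, and if the normal bundle of $f$ has an orthonormal frame $N=(N_1,\dots,N_c)$ with $|dN|\leq C$. A \emph{$C$-isotopy} is a path of maps $f^u$, $0\leq u\leq1$, each satisfying \eqref{separation}, such that $|f^u-f^{u'}|\leq C|u-u'|$.

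\begin{lemma}\label{core}
The core of a $C$-tube is $C'$-regular, where $C'$ depends only on $C$, $n$ and $m$. Condition \eqref{separation} requires only the injectivity of $\Psi$ and the bounds on $D\Psi$ and $(D\Psi)^{-1}$.
\end{lemma}

\begin{proof}
Lifting segments shows that, for $r\leq1$, the image of the open ball of radius $r$ about $(p,0)$ contains the open ball of radius $r/C$ about $\Psi(p,0)$. As $\Psi$ is injective, this gives the lower bound in \eqref{separation}. The upper bound and the bound on $\nabla df$ are immediate. To obtain $N$, project the vectors $\partial\Psi/\partial w_i$ to the normal space and orthonormalize.
\end{proof}

\subsection{The spheres of a pinched manifold}
Let $X$ be $b$-pinched and set $r=d(o,\cdot)$. By the Hessian comparison theorem, $A=\nabla^2r$ satisfies
\begin{equation}\label{hessian}
\coth r\leq A\leq b\coth(br)\qquad\text{on }(\nabla r)^\perp.
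\end{equation}
Integration gives $e^{t'-t}\leq\lambda_1\leq\lambda_n\leq2e^{b(t'-t)}$. In particular $\lambda_n\leq2\lambda_1^b$, and so
\begin{equation}\label{pinched q}
\text{condition \eqref{distortion} holds with } q=1+(n-1)b.
\end{equation}
On the set $\{r\geq1\}$, define
$$V(p,t)=\log\frac{d\vol_{G_t}}{d\vol_{G_1}}(p).$$
Then $\partial_tV=\Delta r$, which lies between $n$ and $nb\coth b$.

\begin{lemma}\label{derivatives}
Suppose that each covariant derivative of the curvature of $X$ is bounded. Then $\nabla^jr$ and $\nabla^jV$ are bounded on $\{r\geq1\}$ for every $j\geq1$.
\end{lemma}

\begin{proof}
We first treat $W=r$ by induction on $j\geq3$, the cases $j\leq2$ being known. We then treat $W=V$ by induction on $j\geq1$. In both cases, all derivatives of $\langle\nabla W,\nabla r\rangle$ are already known to be bounded.

Let $U=\nabla^jW$. Commuting covariant derivatives produces only terms that are bounded by the inductive hypothesis. Differentiating $\langle\nabla W,\nabla r\rangle$ a total of $j-1$ times therefore shows that the contraction of $U$ with $\nabla r$ in any slot is bounded. Differentiating $j$ times shows that
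$$\nabla_{\nabla r}U+\sum_{i=1}^jU(\cdot,\dots,A\,\cdot,\dots,\cdot)=O(1),$$
where $A$ acts in the $i$th slot. Since $A\geq1$ on $(\nabla r)^\perp$, these two facts give
$$\tfrac12\,\partial_t|U|^2\leq-|U|^2+C(1+|U|).$$
As $U$ is bounded on the compact set $\{r=1\}$, it is bounded on $\{r\geq1\}$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof section}

We pass from one sphere of $X$ to a much larger one in three steps.
\begin{itemize}
\item[(i)] Corrugate the current embedding. This replaces its distortion by an absolute constant, at the cost of a fixed loss in the thickness of its tubular neighborhood.
\item[(ii)] Magnify by a large factor $S$, so that the neighborhood has thickness comparable to $S$ in each of the $c$ normal directions.
\item[(iii)] Fold the next sphere into this neighborhood. This is possible when the extra volume required is a small multiple of $S^c$, and it increases the distortion by an absolute factor.
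\end{itemize}
Step (i) prevents the losses in Step (iii) from accumulating. The strict inequality $q<m$ pays for Step (i).

\subsection{The method of Nash and Kuiper}
The following proposition is a quantitative version of one stage in the construction of Nash \cite{Nash} and Kuiper \cite{Kuiper}.

\begin{proposition}\label{reset}
There is an absolute constant $C_0\geq1$ with the following property. Given $C\geq1$ and $\ep>0$, there are $\Lambda_0,C'\geq1$, depending only on $n$, $m$, $C$ and $\ep$, such that if $g$ is tame and $f$ is $C$-regular for $g$, then $f$ is joined by a $C'$-isotopy to a map $f'$ for which
\begin{itemize}
\item $|f'-f|\leq\ep$;
\item for every $\Lambda\geq\Lambda_0$, the map $\Lambda f'$ is the core of a $C_0$-tube for $(C\Lambda)^2g$.
\end{itemize}
\end{proposition}

We use Kuiper's corrugation in the form given in \cite{CDS}. For small $\beta\geq0$, the equation
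$$\frac1{2\pi}\int_0^{2\pi}\cos(\alpha\sin\omega)\,d\omega=(1+\beta^2)^{-1/2}$$
has a smooth solution $\alpha(\beta)\geq0$ with $\alpha(0)=0$. Define $\psi=(\psi_1,\psi_2)$ by $\psi(\beta,0)=0$ and
$$\partial_\omega\psi(\beta,\omega)=\sqrt{1+\beta^2}\,\bigl(\cos(\alpha\sin\omega),\sin(\alpha\sin\omega)\bigr)-(1,0).$$
For some absolute $\beta_0>0$, the map $\psi$ is smooth on $[0,\beta_0]\times\R$, is $2\pi$-periodic in $\omega$, vanishes for $\beta=0$, and satisfies
\begin{equation}\label{kuiper}
(1+\partial_\omega\psi_1)^2+(\partial_\omega\psi_2)^2=1+\beta^2,\qquad|\partial_\omega\psi|\leq\tfrac14.
\end{equation}

\begin{lemma}\label{corrugation}
Let $g$ be tame, let $(a,\varphi)$ be one of the pairs in Lemma \ref{forms}, and let $f$ be $C$-regular. Suppose that $\mu\geq0$ satisfies $\mu|d\varphi|_{f^*e}\leq\beta_0/2$. For each $\eta>0$ there is a $C'$-regular map $f_1$, joined to $f$ by a $C'$-isotopy, such that
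$$|f_1-f|\leq\eta\quad\text{and}\quad|f_1^*e-f^*e-\mu^2a^2d\varphi^2|_g\leq\eta.$$
Here $C'$ depends only on $n$, $m$, $C$ and $\eta$.
\end{lemma}

\begin{proof}
Let $\xi$ be the gradient of $\varphi$ in the metric $f^*e$ and let $\ell$ be its length in that metric. Set
$$Y_1=df(\xi)/\ell^2,\qquad Y_2=N_1/\ell.$$
The functions $\ell$, $Y_1$ and $Y_2$ have Lipschitz bounds depending only on $C$, $n$ and $m$. Let $\tilde\ell$, $\tilde Y_1$ and $\tilde Y_2$ be smoothings of them near the support of $a$, and define
$$f_1=f+\frac1\nu\sum_{i=1}^2\psi_i(\mu a\tilde\ell,\nu\varphi)\,\tilde Y_i.$$
If the smoothings are close enough and $\nu$ is then taken large, $f_1$ is as close as we wish to $f$, and $df_1$ is as close as we wish to
$$\mathcal{A}=df+\sum_{i=1}^2\partial_\omega\psi_i(\mu a\ell,\nu\varphi)\,Y_i\otimes d\varphi.$$
These choices, and the resulting bound on $\nabla df_1$, depend only on $n$, $m$, $C$ and $\eta$.

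The vectors $Y_1$ and $Y_2$ are orthogonal and have length $1/\ell$. For a tangent vector $v$, we have $\langle df(v),Y_1\rangle=d\varphi(v)/\ell^2$ and $\langle df(v),Y_2\rangle=0$. Hence \eqref{kuiper} gives
$$|\mathcal{A}v|^2=|df(v)|^2+\mu^2a^2d\varphi(v)^2,\qquad|\mathcal{A}v-df(v)|\leq\tfrac14|df(v)|.$$
This proves the estimate on $f_1^*e$, and we may assume that $|df_1(v)-df(v)|\leq\frac13|df(v)|$. Projecting $N$ to the normal space of $f_1$ and orthonormalizing then yields a frame with bounded derivative.

It remains to check the lower bound in \eqref{separation} for $f^u=f+u(f_1-f)$. Let $r_0=1/(10C^2)$. Along a unit speed geodesic of length at most $r_0$, the velocity of the image under $f$ stays within $|v_0|/10$ of its initial value $v_0$, and $|v_0|\geq1/C$. The velocity of the image under $f^u$ thus stays within $|v_0|/2$ of $v_0$. This settles the case $d_g(p,p')\leq r_0$. The other case follows from \eqref{separation} for $f$ once $|f_1-f|\leq r_0/(4C)$.
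\end{proof}

\begin{proof}[Proof of Proposition \ref{reset}]
Choose an integer $P$ such that $\mu=C/\sqrt P$ satisfies $4C\mu\leq\beta_0/2$. Apply Lemma \ref{corrugation} $P$ times for each of the $J$ pairs, with errors whose sum is at most $\min\{\ep,1/(2C^2)\}$. The induced metric remains at least $g/(4C^2)$ throughout, so the hypothesis on $\mu$ holds at each application. The final map $f'$ is regular with a constant depending only on $n$, $m$, $C$ and $\ep$. Moreover,
$$f'^*e\simeq C^2g$$
with absolute constants, because $f^*e\leq C^2g$ and we have added $C^2\sum a_j^2d\varphi_j^2$.

Let $\tilde N$ be a smoothing of the normal frame of $f'$, within $1/10$ of it in operator norm, and set
$$\Psi(p,w)=\Lambda f'(p)+\tilde N(p)w.$$
For the metric $(C\Lambda)^2g+dw^2$, we have $\nabla D\Psi=O(1/\Lambda)$. In orthonormal frames, $D\Psi$ is within $O(1/\Lambda)$ of the matrix $(C^{-1}df'\mid\tilde N)$, which has absolute bounds together with its inverse. If $\Psi(p,w)=\Psi(p',w')$, then $d_g(p,p')=O(1/\Lambda)$ by \eqref{separation}. The two points therefore lie in a convex coordinate region on which $D\Psi$ is within $O(1/\Lambda)$ of a constant matrix of this kind, and so they coincide when $\Lambda$ is large.
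\end{proof}

\subsection{Folding}
A long box can be folded into a shorter and wider one of comparable volume; see Guth \cite{Guth} for a systematic study of such maps. We need a version on a manifold, where the direction and the amount of folding vary from point to point.

In this subsection the data range over a bounded family. We call a path $\Phi^u$, $0\leq u\leq1$, of embeddings with a common source and target \emph{controlled} if $\Phi^0(p,0)=(p,0)$ for all $p$, and if $|D\Phi^u|$, $|(D\Phi^u)^{-1}|$ and $|\partial_u\Phi^u|$ have a bound that is independent of $u$ and of the member of the family. This bound need not be absolute.

\begin{proposition}\label{folding}
There is an absolute constant $C_*\geq1$ with the following property. Let $R\geq1$, and let $(g,g')$ range over a bounded family of pairs of metrics with
$$g'\geq g\quad\text{and}\quad d\vol_{g'}\leq R^c\,d\vol_g.$$
For all sufficiently large $L$, each member of the family admits a controlled path
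$$\Theta^u\colon(M\times I^c,\,L^2g'+dw^2)\to(M\times(-C_*R,C_*R)^c,\,L^2g+dw^2)$$
such that $\Theta^1$ is a $C_*$-embedding and $\Theta^1(p,0)$ is within distance $C_*R$ of $(p,0)$ for all $p$.
\end{proposition}

We will reduce this to the case of a single direction.

\begin{lemma}\label{one fold}
Let $(\gamma,\theta,\rho)$ range over a bounded family, where $\gamma$ is a metric, $\theta$ is a $1$-form and $\rho\geq1$ is a function. Set $\gamma'=\gamma+\theta^2$ and $K=(1+|\theta|_\gamma^2)^{1/2}$. For all sufficiently large $L$, there is a controlled path
$$\Phi^u\colon\bigl(\{|w|<\rho(p)\},\,L^2\gamma'+dw^2\bigr)\to\bigl(\{|w|<4K(p)\rho(p)\},\,L^2\gamma+dw^2\bigr)$$
of embeddings between subsets of $M\times\R$ such that $\Phi^1$ is a $C$-embedding, and each $\Phi^u$ moves the coordinate $p$ by at most $C\rho(p)$ in the metric $L^2\gamma$. The constant $C$ is absolute.
\end{lemma}

We first show how the lemma implies the proposition.

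\begin{proof}[Proof of Proposition \ref{folding}]
Apply Lemma \ref{forms} to a fixed tame multiple of $g'$ and scale back. This gives forms $\theta_1,\dots,\theta_J$ in a bounded family with $\sum\theta_j^2\simeq g'$. Set
$$\gamma_j=g+\theta_1^2+\dots+\theta_j^2,\qquad K_j=(1+|\theta_j|^2_{\gamma_{j-1}})^{1/2}.$$
Then $\gamma_J\simeq g'$ with absolute constants. For large $L$, the identity from $L^2g'$ to $L^2\gamma_J$ is thus an embedding with an absolute constant, and we may replace $g'$ by $\gamma_J$. Since $K_j$ is the ratio of the volume forms of $\gamma_j$ and $\gamma_{j-1}$, we have
\begin{equation}\label{product}
K_1\cdots K_J\lesssim R^c\quad\text{at every point.}
\end{equation}

We divide the passage from $\gamma_{j-1}$ to $\gamma_j$ into $c$ steps. The $l$th step adds the square of the form
$$K_j^{(l-1)/c}\left(\frac{K_j^{2/c}-1}{K_j^2-1}\right)^{1/2}\theta_j.$$
The coefficient is a smooth positive function of $K_j^2\in[1,\infty)$, so these forms also lie in a bounded family. Each of the $c$ steps multiplies the volume form by $K_j^{1/c}$.

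We now undo the $Jc$ steps in reverse order, starting from $M\times I^c$. At each stage we have a domain $\{|w_l|<\rho_l(p),\ 1\leq l\leq c\}$, and initially $\rho_l=1$. To undo the $l$th step for the index $j$, apply Lemma \ref{one fold} in the variables $(p,w_l)$ and leave the other $w_i$ unchanged. When $L$ is large, each $\rho_i$ changes by a factor of at most $2$ along the displacement of $p$. The image therefore lies in the domain obtained by multiplying $\rho_l$ by $4K_j^{1/c}$ and the other widths by $2$. By \eqref{product}, all the widths that occur are at most
$$4^{Jc}(K_1\cdots K_J)^{1/c}\lesssim R.$$
Let $\Theta^u$ be the composition of the $Jc$ maps. Their number is absolute, and each intermediate metric dominates $g$, so the required estimates follow.
\end{proof}

The model for Lemma \ref{one fold} is a line in the plane from which a number of fingers have been pushed out. Fix $T\geq50$. Fix also a smooth, odd, nondecreasing function $\zeta$ with $\zeta=1$ on $[2,\infty)$ and $\zeta'\geq\frac14$ on $[-1,1]$. A \emph{profile} is a finite set of pairs $(t_j,h_j)$ such that $h_j\geq0$ and $|t_i-t_j|\geq10$ for $i\neq j$. Given a profile, set
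\begin{equation}\label{sigma}
\sigma(t)=t+\sum_jh_j\,\zeta\Bigl(\frac{t-t_j}T\Bigr).
\end{equation}

\begin{lemma}\label{planar}
There are absolute constants $C\geq1$ and $0<\tau<\frac12$ such that one can assign to each profile a $C$-embedding $E_0\colon\R\times I\to\R^2$ for which $E(t,w)=E_0(\sigma(t),w)$ has the following properties.
\begin{itemize}
\item[(a)] $E$ depends smoothly on $(t,w)$ and on the parameters $t_j$ and $h_j$, and the construction commutes with translations of the first coordinate.
\item[(b)] $|E_1(t,w)-t|\leq2T+3$ and $|E_2(t,w)|\leq1+\max_jh_j$, where $E=(E_1,E_2)$.
\item[(c)] $E(t,w)$ is unchanged if we delete a pair with $h_j=0$ or $|t_j-t|>3T$. For the empty profile, $E(t,w)=(t,\tau w)$.
\end{itemize}
\end{lemma}

\begin{proof}
In the horizontal axis, replace each segment $[t_j-1,t_j+1]\times\{0\}$ by the other three sides of the rectangle of height $h_j$ above it. Let $P$ be the arclength parameterization of the resulting polygon, normalized by
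$$P\Bigl(t+\sum_jh_j\operatorname{sign}(t-t_j)\Bigr)=(t,0)\quad\text{whenever }|t-t_j|\geq1\text{ for all }j.$$
Let $\Gamma$ be the convolution of $P$ with a fixed even mollifier supported in $[-\frac1{10},\frac1{10}]$. The derivatives of $\Gamma$ have absolute bounds, and $|\Gamma-P|\leq\frac1{10}$.

The vector $P'$ takes the values $e_1$ and $\pm e_2$. Between an ascending side and a descending side there is always a horizontal segment of length at least $2$. If $|v-v'|\leq1$, then only one of $\pm e_2$ occurs within $\frac1{10}$ of the interval between $v$ and $v'$. For that sign, $\langle\Gamma',e_1\pm e_2\rangle=1$ on the interval. If $|v-v'|\geq1$, then the part of $P$ between $v$ and $v'$ is a monotone staircase or contains a horizontal segment of length $2$, and so $|P(v)-P(v')|\geq1/\sqrt2$. In either case,
$$|\Gamma(v)-\Gamma(v')|\geq\tfrac12\min\{1,|v-v'|\}.$$
It follows that $E_0(v,w)=\Gamma(v)+\tau w\,\Gamma'(v)^\perp$ is a $C$-embedding for a small absolute $\tau$. Here $\perp$ denotes the rotation taking $e_1$ to $e_2$.

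The distribution $P''$ is a sum of point masses with fixed coefficients, located at points that depend linearly on the $t_j$ and $h_j$. This gives (a).

Given $t$, choose $t^-\in[t-2T-2,t-2T]$ and $t^+\in[t+2T,t+2T+2]$ at distance at least $1$ from every $t_j$. Then
$$\operatorname{sign}(t^--t_j)\leq\zeta((t-t_j)/T)\leq\operatorname{sign}(t^+-t_j)\quad\text{for all }j.$$
The first coordinate of $P$ is nondecreasing, so its value at $\sigma(t)$ lies in $[t^-,t^+]$. This gives (b).

Finally, deleting a pair with $t_j>t+3T$ increases $\sigma(t)$ by $h_j$, and it increases by $h_j$ the parameter of every point of the polygon to the left of that finger. The relevant part of the polygon lies to the left of the finger, so $E(t,w)$ is unchanged. The case $t_j<t-3T$ is symmetric, and the remaining claims in (c) are clear.
\end{proof}

The kernel of $\theta$ need not be integrable, and so the fingers cannot be erected along closed hypersurfaces tangent to it. We erect them along many disjoint discs instead. The averaging in \eqref{sigma} makes it unnecessary for the discs to fit together. It suffices that each flow line meets them often.

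\begin{proof}[Proof of Lemma \ref{one fold}]
We may assume that $\rho=1$. Indeed, the data $\gamma/\rho^2$ and $\theta/\rho$ have the same function $K$, and we can conjugate the maps obtained for them by $(p,w)\mapsto(p,\rho(p)w)$. For bounded $w$, this map rescales the metrics by the factor $\rho(p)$, up to errors that tend to zero in $C^2$ as $L\to\infty$. The bounds persist because $\rho\geq1$, and because $\rho$ changes by a factor tending to $1$ along the displacement.

We will choose an absolute constant $T$, then a large number $B$ depending on the family, and finally $L$. The symbol $o(1)$ denotes an error that tends to zero in $C^2$ as $L\to\infty$, uniformly over the family.

\smallskip
\emph{Charts.} Multiplying $\theta^\sharp/|\theta|$ by a cutoff function of $K$, we obtain a vector field $Z$ with $|Z|\leq1$ that lies in a bounded family and equals $\theta^\sharp/|\theta|$ on $\{K\geq3/2\}$. Let $\Fl_t$ be the flow of $Z/L$. For $p$ with $K(p)\geq7/4$, identify $Z(p)^\perp$, with the norm $L^2\gamma$, with $\R^{n-1}$, and set
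$$\kappa_p(y,t)=\Fl_t(\exp_py),\qquad\Bx_p(a)=\kappa_p(\{|y|\leq aB,\ |t|\leq aT\}).$$
For large $L$, the map $\kappa_p$ is a chart on $\Bx_p(20)$. In this chart the flow is translation in $t$, and
\begin{equation}\label{flat}
K=K(p)+o(1),\quad L^2\gamma=dy^2+dt^2+o(1),\quad L^2\gamma'=dy^2+K(p)^2dt^2+o(1).
\end{equation}
Consequently, the transition between two such charts has the form
\begin{equation}\label{transition}
(y,t)\mapsto(Oy+y_0,\,t+t_0)+o(1),\qquad O\text{ orthogonal}.
\end{equation}

\smallskip
\emph{Discs.} Successively choose points $z_1,z_2,\dots$ in $\{K\geq2\}$, with $z_i\notin\Bx_{z_j}(\frac12)$ for $j<i$, for as long as possible. By \eqref{transition}, the sets $\Bx_{z_i}(\frac15)$ are disjoint. Hence the process terminates, and the sets $\Bx_{z_i}(\frac12)$ cover $\{K\geq2\}$. Comparing volumes, we see that each $\Bx_{z_i}(5)$ contains at most $n_0=2\cdot30^n$ of the chosen points. Set $T=50n_0$.

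We claim that there are $s_i\in[0,T/2]$ such that any flow line takes time at least $10$ between visits to the discs
$$\Delta_i=\kappa_{z_i}(\{|y|\leq2B,\ t=s_i\}).$$
Suppose that $s_j$ has been chosen for $j<i$. If $\Delta_j$ meets $\kappa_{z_i}(\{|y|\leq2B,\ -10\leq t\leq T/2+10\})$, then $z_j\in\Bx_{z_i}(5)$. By \eqref{transition}, the $t$-coordinate of the chart $\kappa_{z_i}$ varies by less than $1$ on $\Delta_j$. Thus at most $n_0$ earlier discs are relevant, and each rules out an interval of length at most $21$. Since $21n_0<T/2$, a suitable $s_i$ exists. Returns to the same disc take longer than $10$ because $\kappa_{z_i}$ is injective. This proves the claim.

Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[3/2,\infty)$. To the point $\kappa_{z_i}(y,s_i)$ of $\Delta_i$ we assign the height $K(z_i)\chi(|y|/B)$.

\smallskip
\emph{The maps.} Given $p\in M$, let $t_j$ be the times in $[-10T,10T]$ at which $\Fl_t(p)$ lies in a disc, and let $h_j$ be the corresponding heights. For large $L$, this profile has the following properties:
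\begin{equation}\label{heights}
\begin{aligned}
&h_j\leq2K(p)\text{ for all }j;\\
&\text{if }K(p)\geq2,\text{ then }|t_j|\leq T\text{ and }h_j\geq K(p)/2\text{ for some }j.
\end{aligned}
\end{equation}
Let $E$ be the map of Lemma \ref{planar} for the profile $\{(t_j,uh_j)\}$, and define
$$\Phi^u(p,w)=\bigl(\Fl_{E_1(0,w)}(p),\,E_2(0,w)\bigr).$$
This is smooth by Lemma \ref{planar}(a) and (c), since the heights vanish near the edges of the discs. Also $\Phi^0(p,w)=(p,\tau w)$. Lemma \ref{planar}(b) and \eqref{heights} show that $p$ moves by at most $3T$ and that the image lies in $\{|w|<4K\}$.

Suppose that $\Phi^u(p,w)=\Phi^u(p',w')$, and let $a$ and $a'$ be the flow times used for the two points. Then $p'=\Fl_t(p)$ with $t=a-a'$, and $|t|\leq6T$. By Lemma \ref{planar}(a) and (c), the map $E$ associated with $p$ satisfies $E(t,w')=E(0,w)$. As $E$ is injective, $t=0$ and $w=w'$. Thus $\Phi^u$ is injective.

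\smallskip
\emph{Estimates.} If $K(p)<7/4$, then $\Phi^u(\cdot,w)=(\cdot,\tau w)$ near $p$, and the required bounds hold for large $L$. Otherwise, in the chart $\kappa_p$ and near $(y,t)=(0,0)$, we have
$$\Phi^u(y,t,w)=(y,E^y(t,w)),$$
where $E^y$ corresponds to a profile $\{(t_j(y),uh_j(y))\}$. By \eqref{transition}, the first and second derivatives of $t_j(y)$ tend to zero as $L\to\infty$, and those of $h_j(y)$ are $O(K(p)/B)+o(1)$. The profiles range over a compact set that does not depend on $B$ or $L$. Choosing $B$ and then $L$ large, we can therefore make all first and second derivatives of $E^y$ that involve $y$ as small as we wish.

For the other derivatives, take $u=1$. Since $T$ is absolute, \eqref{sigma} and \eqref{heights} give
$$\sigma'(0)\simeq K(p),\qquad|\sigma''(0)|\lesssim K(p),$$
with absolute constants; when $K(p)<2$, the lower bound is just $\sigma'\geq1$. By \eqref{flat}, arclength along the flow in the source is $K(p)t$, up to a negligible error. In this variable, the first derivative of $\sigma$ is comparable to $1$ and its second derivative has an absolute bound. As $E_0$ is an embedding with an absolute constant, so is $\Phi^1$.

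For general $u$ we still have $\sigma'\geq1$. Hence $D\Phi^u$ is block triangular with uniformly bounded entries and inverse. Finally, $\partial_u\Phi^u$ is uniformly bounded by Lemma \ref{planar}(a), and so the path is controlled.
\end{proof}

\subsection{Combining the two methods}
We now carry out Steps (i)--(iii) at all scales.

\begin{proposition}\label{iteration}
There is an absolute constant $\Lambda_*$ with the following property. Let $S\geq2$, and let $g_0,g_1,\dots$ be metrics on $M$, with distance functions $d_k$, such that the pairs $(g_k,g_{k+1})$ form a bounded family and
\begin{equation}\label{growth}
g_{k+1}\geq(\Lambda_*S)^2g_k,\qquad d\vol_{g_{k+1}}\leq\Lambda_*^{-1}S^m\,d\vol_{g_k}.
\end{equation}
Then there are maps $F_s\colon M\to\R^m$, $0\leq s\leq\infty$, and a constant $C$ such that $F_0$ is the standard inclusion and
\begin{itemize}
\item[(a)] $C^{-1}\min\{1,d_k(p,p')\}\leq S^s|F_s(p)-F_s(p')|\leq Cd_k(p,p')$ for $k\leq s\leq k+1$;
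\item[(b)] $|F_s-F_{s'}|\leq CS^{-s}\min\{1,s'-s\}$ for $s<s'\leq\infty$;
\item[(c)] $|F_\infty(p)-F_\infty(p')|\geq C^{-1}S^{-k}$ whenever $d_k(p,p')\geq1$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{core}, there is an absolute $C_1\geq1$ such that any tube obtained by composing a $C_*$-embedding with a $C_0$-embedding has a $C_1$-regular core. Set $\ep=1/(16C_1)$, and let $\Lambda_0$ be given by Proposition \ref{reset} for $C_1$ and $\ep$. Choose $\Lambda_*\geq C_1$ so that
$$\Lambda_*^{1/c}\geq\max\{C_*\Lambda_0,\ C_0C_*/\ep\}.$$
All of these constants are absolute.

Set $R=S\Lambda_*^{-1/c}$. By \eqref{growth}, the pairs $g=(C_1S)^2g_k$, $g'=g_{k+1}$ satisfy $g'\geq g$ and $d\vol_{g'}\leq R^c\,d\vol_g$. In particular $R\geq1$. Let $L\geq1$ be so large that Proposition \ref{folding} applies to these pairs and that every $L^2g_k$ is tame. We will construct maps $f_k$ that are $C_1$-regular for $L^2g_k$.

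The standard inclusion is regular, with some constant, for a fixed tame multiple of $g_0$. Increasing $L$ if necessary, we obtain from Proposition \ref{reset} a map $f_0$ that is the core of a $C_0$-tube for $L^2g_0$, and hence is $C_1$-regular. It is joined to the inclusion by the isotopy of that proposition followed by a path of dilations.

Given $f_k$, Proposition \ref{reset} provides $f'$ with $|f'-f_k|\leq\ep$, and a $C_0$-tube $\Psi$ for $(C_1\Lambda_0L)^2g_k$ with core $\Lambda_0f'$. Let $\Lambda_1=S/\Lambda_0$, so that $\Lambda_1\geq C_*R\geq1$. The map
$$\tilde\Psi(p,w)=\Lambda_1\Psi(p,w/\Lambda_1)$$
is a $C_0$-embedding of $M\times(-\Lambda_1,\Lambda_1)^c$ for the metric $(C_1SL)^2g_k+dw^2$, and $\tilde\Psi(\cdot,0)=Sf'$. We may therefore compose it with the maps $\Theta^u$ of Proposition \ref{folding}. The core $f_{k+1}$ of $\tilde\Psi\circ\Theta^1$ is $C_1$-regular for $L^2g_{k+1}$, and
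$$|f_{k+1}-Sf'|\leq C_0C_*R\leq\ep S.$$
This completes the induction and shows that $|S^{-1}f_{k+1}-f_k|\leq2\ep$.

Thus $S^{-k}f_k$ converges to a map $F_\infty$, and
$$|F_\infty-S^{-k}f_k|\leq4\ep S^{-k}=S^{-k}/(4C_1).$$
If $d_k(p,p')\geq1$, then $|f_k(p)-f_k(p')|\geq1/C_1$, and (c) follows.

Finally, join $f_k$ to $f'$ by the isotopy of Proposition \ref{reset}, and join $f'$ to $S^{-1}f_{k+1}$ by the maps $S^{-1}\tilde\Psi\circ\Theta^u(\cdot,0)$. By Lemma \ref{core} and the uniform comparability of $g_k$ and $g_{k+1}$, the concatenation is an isotopy for $g_k$ whose constant does not depend on $k$. When $k=0$, precede it by the isotopy from the inclusion to $f_0$. Multiplying by $S^{-k}$ and parameterizing by $[k,k+1]$ defines $F_s$, and (a) and (b) follow.
\end{proof}

\subsection{The embedding in hyperbolic space}
We apply Proposition \ref{iteration} to the level sets of the volume density $V$, rather than to the spheres about $o$. On these level sets the volume form grows at a constant rate. The sphere at each scale is then placed in a horosphere of $\Hyp^{m+1}$, in the spirit of the cone construction of \cite{BS}.

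\begin{proof}[Proof of Theorem \ref{refined}]
Condition \eqref{distortion} forces $q\geq n$, so that $m>n$. Fix $q<q'<m$, and let $S\geq2$ be a large number. For $s\geq0$, the level set
$$\Sigma_s=\{V=q's\log S\}$$
is the graph of a function $t_s$ on $M$, and $t_0=1$. Let $g_s$ be the metric on $M$ that equals $G_{t_s(p)}$ at $p$. Then
$$d\vol_{g_{k+1}}=S^{q'}d\vol_{g_k},$$
and \eqref{distortion} gives $g_{k+1}\geq C^{-2/q}S^{2q'/q}g_k$. Hence \eqref{growth} holds when $S$ is large. We fix such an $S$; from now on, constants may depend on $X$ and $S$.

By Lemma \ref{derivatives} and the bound $\partial_tV\geq n$, the hypersurfaces $\Sigma_s$ are graphs with uniformly bounded derivatives in normal coordinate balls of $X$ of a fixed radius. Their induced metrics therefore form a bounded family. The metric $g_s$ is the restriction to $\Sigma_s$ of the metric of $X$ minus $dr^2$, a tensor whose derivatives are bounded. Since $dV$ vanishes on $\Sigma_s$, we have $|dt_s|_{g_s}\lesssim1$, and so $g_s$ is comparable to the induced metric. The vector field $\nabla r/\Delta r$ has bounded derivatives, preserves the coordinate $p$, and carries $\Sigma_k$ to $\Sigma_{k+1}$ in time $q'\log S$. It follows that the pairs $(g_k,g_{k+1})$ form a bounded family. The same estimates show that, in the coordinates $(p,s)$ on $\{r\geq1\}$,
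\begin{equation}\label{coordinates}
\text{the metric of $X$ is comparable to }ds^2+g_s,\quad\text{and}\quad g_s\simeq g_k\text{ for }|s-k|\leq1.
\end{equation}

Let $F_s$ be given by Proposition \ref{iteration}. In the upper half-space model $\Hyp^{m+1}=\R^m\times(0,\infty)$, define
$$\cF(p,s)=(F_s(p),S^{-s})\qquad\text{on }\{r\geq1\}.$$
On the ball $\{r\leq1\}$, send the point with polar coordinates $(p,t)$ to $(tp,2-t)$. The two definitions agree on $\{r=1\}$, and $\cF$ is bi-Lipschitz on the ball. Parts (a) and (b) of Proposition \ref{iteration}, together with \eqref{coordinates}, show that $\cF$ is Lipschitz on $X$.

For the reverse inequality, first let $x=(p,s)$ and $x'=(p',s')$ with $0\leq s\leq s'$. Let $D$ be the hyperbolic distance between their images. The distance formula in the upper half-space gives
$$s'-s\lesssim D,\qquad|F_s(p)-F_{s'}(p')|\leq2S^{-s}\sinh(D/2).$$
By (b), it follows that
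\begin{equation}\label{two bounds}
S^s|F_s(p)-F_s(p')|\lesssim De^D,\qquad S^s|F_\infty(p)-F_\infty(p')|\lesssim e^{2D}.
\end{equation}
If $D$ is below a suitable constant $D_0>0$, then the first estimate and (a) give $d_{\lfloor s\rfloor}(p,p')\lesssim D$. Hence $d_X(x,x')\lesssim D$ by \eqref{coordinates}.

Suppose that $D\geq D_0$. The second estimate in \eqref{two bounds} and (c) show that $d_k(p,p')<1$ for each integer $k$ with $0\leq k\leq s-C(1+D)$, where $C$ is a suitable constant. Take the largest such $k$, or $k=0$ if there is none. In either case $d_k(p,p')\lesssim1$ and $0\leq s-k\lesssim1+D$. Joining $x$ to $x'$ by way of $\Sigma_k$, we find that
$$d_X(x,x')\lesssim(s-k)+(s'-k)+1\lesssim D.$$

Finally, suppose that $r(x)\leq1$ and $x'=(p',s')$, and let $x''=(p',0)$. The last coordinate of $\cF(x)$ is at least $1$, so $d_X(x',x'')\lesssim s'\lesssim D$. Since $\cF$ is Lipschitz, the distance between $\cF(x)$ and $\cF(x'')$ is $\lesssim D$. Both $x$ and $x''$ lie in the ball, and so $d_X(x,x'')\lesssim D$ as well.
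\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $b'>b$ with $m>1+(n-1)b'$. By Shi \cite{Shi}, running the Ricci flow on a complete manifold of bounded curvature for a short time produces a bi-Lipschitz equivalent metric for which each covariant derivative of the curvature is bounded. By Kapovitch \cite{Kapovitch}, the upper and lower bounds for the sectional curvature change by at most a constant multiple of that time. After rescaling, we obtain a $b'$-pinched metric on $X$, bi-Lipschitz equivalent to the given one, with bounded derivatives of curvature. Now apply \eqref{pinched q} and Theorem \ref{refined}.
\end{proof}

\section{A manifold that requires many dimensions}\label{example section}

The example is one of the homogeneous manifolds studied by Pansu \cite{Pansu}. The argument is the length--volume estimate of \cite{Pansu} and Tyson \cite{Tyson}, supplemented by a blow-up that covers the case of equality.

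Recall that an embedding $F$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$\frac{d(F(z),F(z'))}{d(F(z),F(z''))}\leq\eta\left(\frac{d(z,z')}{d(z,z'')}\right)\qquad\text{whenever }z\neq z''.$$

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $X_b$ be $\R\times\R\times\R^{n-1}$ with the metric
$$dt^2+e^{2t}dx^2+e^{2bt}|dy|^2.$$
Its curvature operator is diagonal, with sectional curvatures $-1$, $-b$ and $-b^2$ on the coordinate planes, so $X_b$ is $b$-pinched. The endpoints of the $t$-lines as $t\to+\infty$ identify the complement of one point in $\partial X_b$ with $\R^n$. On bounded sets, a visual metric is comparable to a power of
$$\varrho\bigl((x,y),(x',y')\bigr)=\max\{|x-x'|,\,|y-y'|^{1/b}\}.$$
Translations are isometries of $\varrho$, and the maps $\delta_\lambda(x,y)=(\lambda x,\lambda^by)$ are similarities.

Suppose that $X_b$ embeds quasi-isometrically in $\Hyp^{m+1}$, where $m\leq1+(n-1)b$. We may assume that $m\geq n$. The induced boundary map is a quasisymmetric embedding \cite[Section 6]{BS}. Restricting it to a small ball and dilating, we obtain a quasisymmetric embedding $F$ into $\R^m$ of a neighborhood of $Q=[0,1]^n$ in $(\R^n,\varrho)$.

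Let $\ep$ be the reciprocal of a large integer. Consider the points $z=(i\ep,y)$, where $0\leq i<1/\ep$ and $y$ ranges over a grid of spacing $\ep^b$ in $[0,1]^{n-1}$. Set
$$D_z=|F(z+(\ep,0))-F(z)|.$$
For fixed $y$, the sum of the numbers $D_z$ is at least $|F(1,y)-F(0,y)|\gtrsim1$. There are $\gtrsim\ep^{-(n-1)b}$ values of $y$, so H\"older's inequality gives
\begin{equation}\label{mass}
\sum_zD_z^m\gtrsim\ep^{m-1-(n-1)b}.
\end{equation}
The points $z$ are $\ep$-separated for $\varrho$. By quasisymmetry, the balls $B(F(z),D_z/(2\eta(1)))$ are disjoint, and their radii tend to zero uniformly with $\ep$. If $m=n$, then the exponent in \eqref{mass} is negative, which is impossible because $F(Q)$ is bounded. Hence $m>n$, and \eqref{mass} shows that the compact set $F(Q)$ has positive Lebesgue measure.

Let $F(z_0)$ be a density point of $F(Q)$, and set
$$F_i(z)=\frac{F(z_0+\delta_{1/i}z)-F(z_0)}{|F(z_0+\delta_{1/i}(1,0))-F(z_0)|}.$$
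These maps are normalized and uniformly quasisymmetric, and their domains exhaust $\R^n$. A subsequence converges locally uniformly to a quasisymmetric embedding $F_\infty\colon(\R^n,\varrho)\to\R^m$; see \cite[Chapter 10]{Heinonen}. By density, each point of $\R^m$ is the limit of a sequence $F_i(z_i)$, and by quasisymmetry the sequence $z_i$ is bounded. Thus $F_\infty$ is a homeomorphism of $\R^n$ onto $\R^m$, a contradiction.
\end{proof}

\section{Questions}\label{questions}

Our methods leave the following problems open.

\begin{question}
The manifold $X_b$ has no compact quotient. Is the dimension $\lfloor(n-1)b\rfloor+3$ still optimal among the universal covers of closed $(n+1)$-manifolds with curvature in $[-b^2,-1]$?
\end{question}

\begin{question}
Condition \eqref{distortion} restricts the expansion along every ray, whereas the obstruction in Section \ref{example section} involves a whole family of curves. Suppose that $X$ is the universal cover of a closed negatively curved manifold of dimension $n+1\geq4$, and that $n<m\leq2n$. If the conformal dimension of $\partial X$ is less than $m$, must $X$ admit a bi-Lipschitz embedding in $\Hyp^{m+1}$?
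\end{question}

\begin{question}
Step (ii) of the proof uses the fact that the horospheres of the target expand equally in all directions. Does every $a$-pinched manifold of dimension $n+1$ embed quasi-isometrically in every $b$-pinched manifold of dimension $m+1$ when $m>1+(n-1)ab$? Theorem \ref{main} is the case of a target of constant curvature.
\end{question}

\end{document}
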